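\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\tC}{\widetilde{\mathcal C}}
\newcommand{\m}{\mathfrak m}
\newcommand{\dR}{{\rm dR}}
\newcommand{\cris}{{\rm cris}}
\DeclareMathOperator{\Lie}{Lie}
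\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Arithmetic Torelli maps over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, over $\Z$ and up to the automorphism $-1$, the
intermediate Jacobian identifies the moduli stack of smooth cubic
threefolds with a locally closed substack of $\cA_5$, and we
characterize this substack in every characteristic. Achter's open
immersion for cubic surfaces follows by taking fixed points. We also
prove Deligne's conjecture on the existence of intermediate Jacobians
over $\Z$ for all complete intersections of Hodge level one.
\end{abstract}

\maketitle

\section{Introduction}

A smooth complex cubic threefold is determined by its intermediate
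Jacobian, a principally polarized abelian fivefold. When the threefold
is the triple cover of $\PP^3$ branched along a cubic surface, the
abelian variety has an action of $\Z[\zeta_3]$, and one obtains the ball
quotient uniformization of Allcock, Carlson and Toledo \cite{act}.
Achter \cite[Thm.~A]{achter} proved that this construction gives an open
immersion, over $\Z[\zeta_3,1/6]$, of the moduli of cubic surfaces into
a moduli space of abelian varieties.

These triple covers form a four-dimensional family in the
ten-dimensional stack $\cT$ of smooth cubic threefolds. Our main result
extends Achter's theorem to all of $\cT$ and to all primes. Call a point
of a hypersurface an \emph{ordinary triple point} if its multiplicity is
three and its projectivized tangent cone is smooth.

\begin{theoremintro}\label{tha}
The intermediate Jacobian defines a locally closed immersion
\[
\cT\times B\{\pm1\}\longrightarrow\cA_5
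\]
of stacks over $\Z$. Over an algebraically closed field of any
characteristic, a principally polarized abelian fivefold is in the image
if and only if its theta divisor has exactly one singular point, and
this is an ordinary triple point.
\end{theoremintro}

The factor $B\{\pm1\}$ accounts for quadratic twists. Theorem
\ref{thimmersion} describes the image as a moduli problem over an
arbitrary base, and Corollary \ref{corsurfaces} deduces the theorem for
cubic surfaces.

The morphism in Theorem \ref{tha} is one case of a general construction.
Let $\cC$ be the stack of smooth complete intersections of a fixed
multidegree and of dimension $n=2m+1\ge3$. Suppose that their middle
cohomology has Hodge level one and rank $2g>0$.

\begin{theoremintro}\label{thb}
There is a morphism $\varpi:\cC\to\cA_g$, $Z\mapsto P(Z)$, of stacks
over $\Z$ whose complex fiber is the intermediate Jacobian. It
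identifies $H^1(P(Z))$ with $H^n(Z)(m)$, with integral coefficients, in
\'etale, de Rham and crystalline cohomology. It is unramified, except for
intersections of two quadrics in characteristic two.
\end{theoremintro}

(See Corollary \ref{corperiod}, Proposition \ref{propderham} and Theorem
\ref{thunramified}.)

\subsection{Algebraic period maps}
Deligne \cite{deligne} constructed $\varpi$ over $\Q$. He conjectured
that it extends over $\Z$ \cite[3.3]{deligne}, and that the comparison of
de Rham cohomology is defined over $\Q$ \cite[2.10]{deligne}. For cubic
threefolds, Achter proved the first conjecture over $\Z[1/2]$ and the
second in full \cite{achter}. Ciurca \cite{ciurca} then proved the first
over $\Z$, again for cubic threefolds, by combining Prym varieties in
characteristic two with the purity theorem of Vasiu and Zink \cite{vz}.

Theorem \ref{thb} proves both conjectures for all types, the second in
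an integral form. The existence proof is short. Over the generic point
we follow Achter, Casalaina-Martin and Vial \cite{acv}, whose method
also gives the rational de Rham statement. We then observe that the
criterion of N\'eron--Ogg--Shafarevich supplies everything that purity
requires, so that no Prym construction is needed. The integral de Rham
comparison, which rests on \cite{bms}, reduces unramifiedness to the
injectivity of a cup product. Such injectivity is Flenner's theorem over
$\C$ \cite{flenner}, and Chen, Pan and Zhang \cite[App.~A]{cpz} adapt his
method to arbitrary fields. We include a direct proof of the cases we
need.

\subsection{The Torelli and Schottky problems}
Injectivity of the Torelli map for cubic threefolds on geometric points
is due to Clemens and Griffiths \cite{cg} over $\C$, to Beauville
\cite{beauville} in odd characteristic, and to Ciurca \cite{ciurca} in
characteristic two. Javanpeykar and Loughran \cite[Thm.~4.1]{jl} show
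that the map is also representable over $\Z[1/2]$. The complex image was
characterized by Casalaina-Martin and Friedman \cite{cmf,cm}. In positive
characteristic, the closest result we know is Achter's, for abelian
varieties with a $\Z[\zeta_3]$-action \cite[Sec.~5]{achter}.

The main new step in Theorem \ref{tha} is to show that the stack of
symmetric theta divisors with an ordinary triple point is smooth over
$\Z$. Away from $2$, this locus is cut out by the gradient of an odd
theta function, as in \cite{gh}. That description fails at $2$, where
odd and even cannot be distinguished. We instead combine Welters'
algebraic heat equation \cite{welters} with the vanishing of alternating
determinants of size five.

Two questions are not settled here. We do not prove any injectivity
statement for the other types in Theorem \ref{thb}. And while over $\C$
the word ``ordinary'' may be omitted from Theorem \ref{tha} \cite{cmf},
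we do not know whether this is so in positive characteristic.

\subsection{Outline}
Section \ref{secmoduli} fixes notation and recalls the complex results.
Theorem \ref{thb} is proved in Section \ref{seclevel}. Section
\ref{secthreefolds} describes the theta divisor of a cubic threefold in
any characteristic, and Section \ref{secimage} completes the proof of
Theorem \ref{tha}. Cubic surfaces are treated in Section
\ref{secsurfaces}.

\section{Moduli spaces}\label{secmoduli}

\subsection{Complete intersections}\label{subsecci}
Fix $n=2m+1\ge3$ and degrees $2\le d_1\le\dots\le d_r$. Let $\tC$ be the
scheme of $r$-tuples of forms of these degrees which define a smooth
$n$-fold in $\PP^{n+r}$. It is open in an affine space over $\Z$. Let
$\cC$ be the quotient by ${\rm PGL}_{n+r+1}$ of the corresponding open
subscheme of the Hilbert scheme. Then $\cC$ is smooth over $\Z$, and
$\tC\to\cC$ is smooth and surjective. The Hodge and de Rham cohomology
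of the universal family are locally free and commute with base change,
and the Hodge spectral sequence degenerates \cite{sga7}.

The types of Hodge level one, with $g>0$, are the following
\cite{rapoport}. In the last row, $e$ is defined by
$\omega_Z=\cO_Z(-e)$.
\begin{equation}\label{eqtypes}
\begin{array}{c|cccccc}
(d_1,\dots,d_r)&(2,2)&(2,2,2)&(3)&(3)&(4)&(2,3)\\ \hline
n&\text{odd}&\text{odd}&3&5&3&3\\
e&n-1&n-2&2&4&1&1
\end{array}
\end{equation}
From now on $\cC$ has one of these types. By
\cite[Thms.~1.6 and 1.7]{benoist}, $\cC$ is separated. It is a
Deligne--Mumford stack, except for type $(2,2)$, where this holds over
$\Z[1/2]$ and fails at $2$.

For cubic threefolds we write $\cT$ for $\cC$; its relative dimension is
$10$. Note that the partial derivatives of a smooth cubic form $f$ in five
variables are linearly independent in every characteristic. Indeed, if
$\partial_vf=0$ with $v\ne0$, then $x\mapsto x+\epsilon\, l(x)v$ is an
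infinitesimal automorphism for each linear form $l$, whereas $\cT$ is
Deligne--Mumford.

\subsection{Abelian varieties}\label{subsecab}
Let $\cA_g$ be the stack of principally polarized abelian schemes
$(X,\lambda)$ of dimension $g$. A \emph{theta divisor} on $X$ is a
relative effective Cartier divisor inducing $\lambda$. Theta divisors
form a torsor under $X$, and the symmetric ones form a torsor under
$X[2]$.

Over a field, let $\theta_a=u_{ab}\theta_b$ be local equations of a theta
divisor $\Theta$. The class
\begin{equation}\label{eqc1}
[d\log u_{ab}]\in H^1(X,\Omega^1_X)=\Hom(\Lie X,H^1(X,\cO_X))
\end{equation}
is the isomorphism $\pm d\lambda$. For $0\ne v\in\Lie X$, the section
$\partial_v\theta$ of $\cO_\Theta(\Theta)$ has coboundary
$\pm d\lambda(v)$, and so is nonzero.

Let $\cN'$ be the stack of abelian fivefolds with a symmetric theta
divisor $\Theta$ such that $\cO(-\Theta)\subset\mathcal I^3$, where
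$\mathcal I$ is the ideal of the zero section. It is finite over $\cA_5$.
The cubic term of an equation of $\Theta$ defines a subscheme of
$\PP(\Lie X)$, the space of lines in $\Lie X$. Let $\cN\subset\cN'$ be
the open substack where this is a smooth cubic threefold. Thus there is
a tangent cone morphism
\[
\kappa:\cN\longrightarrow\cT .
\]

\subsection{Complex cubics and lifting}\label{subseccomplex}
We use the following two theorems.

\begin{theorem}[\cite{cg,beauville}]\label{thcg}
Let $Z\subset\PP(V)$ be a smooth complex cubic threefold, with
intermediate Jacobian $J$ and surface of lines $F$. Let
$\psi:F\times F\to J$ be the Abel--Jacobi map
$(\ell,\ell')\mapsto[\ell-\ell']$.
\begin{enumerate}
\item[(a)] The image of $\psi$ is a theta divisor $\Theta$, and
$\psi^{-1}(0)$ is the diagonal as a set.
\item[(b)] The origin is the only singular point of $\Theta$, and it has
multiplicity three.
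\item[(c)] There is an isomorphism $\Lie J\cong V$ under which the
projectivized tangent cone of $\Theta$ at $0$ is $Z$, and the image of
$d\psi$ at $(\ell,\ell')$ is the span of $\ell$ and $\ell'$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Sec.~2.2]{cm}}]\label{thcm}
An indecomposable principally polarized complex abelian fivefold whose
theta divisor has a triple point is the intermediate Jacobian of a smooth
cubic threefold or the Jacobian of a hyperelliptic curve.
\end{theorem}

In statements about a variety over an algebraically closed field $k$, we
may assume that $k$ is countable. Then $k$ embeds in $\C$ if it has
characteristic zero, and otherwise the algebraic closure of $W(k)[1/p]$
is isomorphic to $\C$. We use this to apply the theorems above.

\section{Complete intersections of level one}\label{seclevel}

\subsection{Intermediate Jacobians over a smooth base}
Let $S$ be a smooth $\Z$-scheme, and let $h:Z\to S$ be smooth and
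projective with geometrically connected fibers of dimension $n=2m+1$.
Assume:
\begin{itemize}
\item[$(*)$] for each $s\in S(\C)$, we have $H^{n-2}(Z_s,\Q)=0$, and the
Abel--Jacobi map sends the algebraically trivial cycles of codimension
$m+1$ onto the intermediate Jacobian $J(Z_s)$.
\end{itemize}
This holds for all types in \eqref{eqtypes}; see
\cite[Thm.~6.1]{acv} and its proof. It also holds for Fano threefolds.

Under $(*)$, $\HH=R^nh_*\Z(m)/{\rm torsion}$ is a variation of Hodge
structure of type $(1,0),(0,1)$ on $S(\C)$, principally polarized by the
cup product with the appropriate sign. Let $\HH_\ell$ be the
corresponding lisse sheaf on $S[1/\ell]$. An \emph{intermediate Jacobian}
of $Z/S$ is a principally polarized abelian scheme $j:P\to S$, together
with an isomorphism $\alpha:R^1j_*\Z\to\HH$ of polarized variations on
$S(\C)$, such that each $\alpha\otimes\Z_\ell$ comes from an isomorphism
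$R^1j_*\Z_\ell\to\HH_\ell$ on $S[1/\ell]$.

\begin{theorem}\label{thexist}
An intermediate Jacobian of $Z/S$ exists, and is unique up to unique
isomorphism. Over each generic point of $S$, $\alpha$ is induced by an
algebraic correspondence with rational coefficients which is defined
over the function field.
\end{theorem}

\begin{proof}
We may assume that $S$ is connected, with function field $K$. Fix
$\bar K\subset\C$. Recall that homomorphisms of abelian schemes over a
normal base extend from the generic point \cite[I.2.7]{fc}.

If $(P,\alpha)$ and $(P',\alpha')$ are intermediate Jacobians, then
$\alpha'^{-1}\alpha$ defines an isomorphism between $P_\C$ and $P'_\C$. It
commutes with the Galois action on Tate modules, so it is defined over
$K$ and extends over $S$. It is compatible with the $\ell$-adic
isomorphisms at one point of $S[1/\ell]$, hence everywhere. This proves
uniqueness.

We construct $P_K$ as in \cite{acv}. By $(*)$, there are a smooth
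projective curve $C$ and a cycle $\Gamma$ on $C\times Z_\C$ which induce
a surjection $q:\Pic^0(C)\to J(Z_\C)$. After specializing to $\bar K$ and
adding Galois conjugates, we may assume that $C$, now possibly
disconnected, and $\Gamma$ are defined over $K$. On Tate modules, $q$ is
the Galois-equivariant map
\[
\Gamma_*:H^1(C_{\bar K},\Z_\ell(1))\longrightarrow
H^n(Z_{\bar K},\Z_\ell(m+1))/{\rm torsion}.
\]
So the torsion subgroup of $\ker q$ is Galois stable. It is dense in
$\ker q$, which is therefore defined over $K$. The quotient
$P_K=\Pic^0(C)/\ker q$ is a model of $J(Z_\C)$ whose Tate module is
$\HH_\ell(1)$ for every $\ell$. The cup product is Galois equivariant,
so the polarization is defined over $K$. It identifies $H^1(P_{\bar K})$
with $\HH_\ell$. Since $q$ has a section up to isogeny over $K$, this
identification is induced by a correspondence over $K$.

Next we extend $P_K$. Extensions are unique, so there is a largest open
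$S^\circ\subset S$ over which $P_K$ extends to an abelian scheme. Let
$s\in S$ have codimension one, and choose $\ell$ invertible at $s$. Then
$\HH_\ell$ is unramified at $s$, so $s\in S^\circ$ by the criterion of
N\'eron--Ogg--Shafarevich \cite[7.4/5]{blr}. On a smooth variety of
characteristic zero, abelian schemes extend across closed subsets of
codimension at least two \cite[Sec.~4]{grothendieck}. Hence
$S_\Q\subset S^\circ$.

Now use \cite[Cor.~5]{vz}: if $S$ is smooth over a discrete valuation
ring of mixed characteristic $(0,p)$ with ramification index at most
$p-1$, then an abelian scheme over an open subset containing the generic
fiber and the generic points of the special fiber extends over $S$. This
applies to $\Z_{(p)}$ for every $p$, including $p=2$. Thus $S^\circ=S$.
The principal polarization extends, and so do the $\ell$-adic
isomorphisms, because $S[1/\ell]$ is normal.

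Finally, spread the correspondence out over a dense open
$S'\subset S_\Q$. It induces a morphism of rational variations on
$S'(\C)$. This is an isomorphism of polarized integral variations, since
it is so $\ell$-adically for every $\ell$. It extends over $S(\C)$ as an
isomorphism of local systems, and respects the Hodge filtrations by
continuity.
\end{proof}

\begin{corollary}\label{corperiod}
There is a morphism $\varpi:\cC\to\cA_g$ over $\Z$ whose pullback to any
smooth $\Z$-scheme $S\to\cC$ is the intermediate Jacobian of the induced
family.
\end{corollary}

\begin{proof}
The scheme $\tC$ and its fiber powers over $\cC$ are smooth over $\Z$. By
uniqueness, the intermediate Jacobian over $\tC$ carries a descent datum.
\end{proof}

The same uniqueness argument shows that $\varpi_\Q$ is Deligne's
morphism.

\subsection{De Rham and crystalline cohomology}

\begin{proposition}\label{propderham}
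Over $\tC$, the isomorphism $\alpha\otimes\cO$ comes from an isomorphism
of vector bundles
\[
\alpha_\dR:H^1_\dR(P/\tC)\longrightarrow H^n_\dR(Z/\tC)(m),
\]
defined over $\Z$ and compatible with filtrations, connections and
polarizations. For every prime $p$, it induces an isomorphism of
$F$-crystals on $\tC_{\F_p}$.
\end{proposition}

\begin{proof}
The correspondence of Theorem \ref{thexist} defines $\alpha_\dR$ over the
function field. As it agrees with the holomorphic isomorphism
$\alpha\otimes\cO$, it is an isomorphism over $\tC_\Q$, with the stated
compatibilities. Since $\tC$ is normal, it remains to show that it is an
isomorphism at the generic point $\eta$ of each $\tC_{\F_p}$.

Let $k$ be an algebraic closure of the residue field of $\eta$, and put
$W=W(k)$. Sending the affine coordinates $t_i$ on $\tC$ to their
Teichm\"uller representatives gives a faithfully flat map
$\cO_{\tC,\eta}\to W$. It intertwines the Frobenius lift
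$t_i\mapsto t_i^p$ with the Frobenius of $W$. So both integrality and
compatibility with Frobenius may be checked over $W$.

Let $Y/W$ be smooth and proper with torsion-free crystalline cohomology.
By \cite[Thm.~14.6(iii)]{bms}, the lattice
\[
H^i_\dR(Y/W)=H^i_\cris(Y_k/W)\subset
D_\cris\bigl(H^i(Y_{\overline{W[1/p]}},\Q_p)\bigr)
\]
is obtained from $H^i(Y_{\overline{W[1/p]}},\Z_p)$ by a tensor functor,
namely the specialization to $W$ of the Breuil--Kisin module. This
applies to $Z_W$ and to $P_W$. The comparison isomorphism is compatible
with algebraic correspondences \cite[Sec.~3]{bs}. Hence, up to the
identification of Tate twists, $\alpha_\dR$ is $D_\cris$ of the
isomorphism $\alpha\otimes\Z_p$. It therefore commutes with Frobenius,
and carries $H^1_\dR(P_W/W)$ onto $p^aH^n_\dR(Z_W/W)$ for some $a\in\Z$.
Both lattices are self-dual and $\alpha_\dR$ is an isometry, so $a=0$.

The Hodge filtrations are by subbundles and correspond generically, so
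they correspond everywhere.
\end{proof}

\subsection{The differential}

\begin{theorem}\label{thunramified}
The morphism $\varpi$ is unramified unless $\cC$ has type $(2,2)$. For
that type it is unramified over $\Z[1/2]$, but not over $\Z$.
\end{theorem}

\begin{proof}
The last assertion holds because $\cA_g$ is Deligne--Mumford and $\cC$ is
not. In the other cases, let $Z\subset\PP(V)$ be a point of $\cC$ over an
algebraically closed field $k$, with equations $f_1,\dots,f_r$, tangent
bundle $T$ and canonical bundle $\omega=\cO(-e)$. The tangent space to
$\cC$ at $Z$ embeds in $H^1(T)$. The graded Gauss--Manin connection is
cup product with the Kodaira--Spencer class \cite[1.4.1.7]{katz}. By
Proposition \ref{propderham}, it thus suffices to show that
\[
H^1(T)\longrightarrow\Hom\bigl(H^m(\Omega^{m+1}),H^{m+1}(\Omega^m)\bigr)
\]
is injective. By Serre duality, its kernel is the annihilator of the
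image of the product
\[
\mu:H^m(\wedge^mT\otimes\omega)^{\otimes2}\longrightarrow
H^{n-1}(\wedge^{n-1}T\otimes\omega^2)=H^1(T)^*.
\]

Put $N=\bigoplus\cO(d_j)$ and $\Sigma=\ker(V\otimes\cO(1)\to N)$, so that
$\Sigma/\cO=T$. There are Koszul resolutions, compatible with products
up to sign,
\begin{equation}\label{eqkoszul}
0\to\wedge^q\Sigma\to\wedge^q(V(1))\to\wedge^{q-1}(V(1))\otimes N
\to\dots\to\Sym^qN\to0.
\end{equation}
The sheaves $\cO_Z(a)$ have no cohomology in degrees $1,\dots,n-1$. So
the connecting map
$H^0(\Sym^qN(t))\to H^q(\wedge^q\Sigma(t))$ is surjective for $q\le n-1$.
By \eqref{eqtypes} we have $md_1\ge e$, and thus $\Sym^mN\otimes\omega$
is a sum of sheaves $\cO(a)$ with $a\ge0$. Projective normality shows
that
\[
H^0(\Sym^mN\otimes\omega)^{\otimes2}\longrightarrow
H^0(\Sym^{n-1}N\otimes\omega^2)
\]
is surjective. Hence the image of $\mu$ contains that of
$H^{n-1}(\wedge^{n-1}\Sigma\otimes\omega^2)$. Dually, it is enough to
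prove the injectivity of
$H^1(\Omega^{n-1}(e))\to H^1(\wedge^{n-1}\Sigma^*(e))$.

Let $E_q=\bigoplus_tH^0(\wedge^q\Sigma^*(t))$, and call $t$ the weight.
Contraction with the Euler vector field makes $E_\bullet$ a complex. The
sequences $0\to\Omega^q\to\wedge^q\Sigma^*\to\Omega^{q-1}\to0$ identify
the kernel in question with the weight $e$ part of $H_{n-2}(E_\bullet)$.

Let $B$ be the homogeneous coordinate ring of $Z$, and consider
\[
\mathcal K=B\otimes\wedge^\bullet V^*\otimes\Gamma^\bullet(u_1,\dots,u_r).
\]
Here $V^*$ has degree $1$ and weight $1$, and $u_j$ is a divided power
variable of degree $2$ and weight $d_j$. There are two differentials on
$\mathcal K$: Euler contraction $\varepsilon$, and
$\delta=\sum df_j\wedge\partial/\partial u_j$. They anticommute, since
$\varepsilon(df_j)=d_jf_j=0$ in $B$. The part of $(\mathcal K,\delta)$ in
which the exterior and divided power exponents add up to $q$ consists of
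the twisted global sections of the dual of \eqref{eqkoszul}. For
$q\le n-1$ it resolves $E_q$, by the same vanishing as before. Therefore
$H_{n-2}(E_\bullet)$ is the total homology of $\mathcal K$ in degree
$n-2$.

On the other hand, the $\varepsilon$-homology of $\mathcal K$ is
\[
\Tor^{\Sym V^*}_\bullet(B,k)\otimes\Gamma^\bullet(u)=
\wedge^\bullet(w_1,\dots,w_r)\otimes\Gamma^\bullet(u_1,\dots,u_r),
\]
where $w_j$ has weight $d_j$ and $df_j$ represents $d_jw_j$. Except for
type $(2,2)$, $e$ is not a nonnegative integral combination of the $d_j$,
so there is nothing in weight $e$. For type $(2,2)$, the induced
differential is $2\sum w_j\wedge\partial/\partial u_j$. If $2$ is
invertible, it is exact in positive weight.
\end{proof}

\section{Cubic threefolds}\label{secthreefolds}

The next proposition is known by Prym theory; see \cite{beauville}, and
\cite{ciurca} for characteristic two. We deduce it for $P(Z)$, uniformly
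in the characteristic, from Theorem \ref{thcg}.

\begin{proposition}\label{proptheta}
Let $Z$ be a smooth cubic threefold over an algebraically closed field
$k$. Then $P(Z)$ has a symmetric theta divisor which is smooth away from
the origin, and has there a triple point whose projectivized tangent cone
is isomorphic to $Z$.
\end{proposition}

\begin{proof}
We may assume that $k$ is countable of characteristic $p>0$. Lift $Z$ to
a cubic $\{f=0\}\subset\PP(V)$ over a finite extension $R$ of $W(k)$,
with fraction field $K$. We take $K$ so large that the objects of Theorem
\ref{thcg} are defined over it. Write $P$ for the intermediate Jacobian
over $R$, and $\Theta$ for the closure of $\Theta_K$, a symmetric theta
divisor.

The scheme of lines $F$ is smooth and projective over $R$, with
geometrically connected fibers \cite{ak}. Put $Y=F\times_RF$, and let
$Y^\circ$ be the complement of the diagonal. By the N\'eron property,
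$\psi$ extends to $Y\to P$, and its image is $\Theta$. In particular
$\Theta_k$ is irreducible. It is reduced, because $\Theta_k=aD$ implies
$1=a^5\chi(\cO(D))$.

A pair of skew lines spans a hyperplane, whose equation gives a line
subbundle $\cG\subset V^*\otimes\cO$ on a dense open subset of $Y$. We
claim that $\cG$ extends to a subbundle over $Y^\circ$. Near a point
where the distinct lines $\ell,\ell'$ meet, choose a frame
$e_0,\dots,e_4$ of $V\otimes\cO$ such that
\[
\ell=\langle e_0,e_1\rangle,\qquad
\ell'=\langle e_0+ae_3+be_4,\,e_2\rangle,
\]
where $a$ and $b$ vanish at the point. Taylor's formula gives
\[
0=f(e_0+ae_3+be_4)-f(e_0)=aa'+bb',
\]
where $a'$ and $b'$ take the values $\partial_3f(e_0)$ and
$\partial_4f(e_0)$ at the point. There the differential of $f$ at $e_0$
is nonzero and kills $e_0,e_1,e_2$. Hence $a'e_3^*+b'e_4^*$ is a nowhere
vanishing linear form which kills $\ell$ and $\ell'$. This proves the
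claim.

Let $\Omega=(\Lie P)^*$. Scale the isomorphism of Theorem \ref{thcg}(c)
to get an $R$-linear map $\phi:\Omega\to V^*$ with $\phi_k\ne0$. Consider
the conormal map $d\theta:\cO_\Theta(-\Theta)\to\Omega\otimes\cO_\Theta$.
Its pullback to $Y_K$ kills the image of $d\psi$, so
$\phi\circ\psi^*d\theta$ factors through a map of line bundles
\[
s:\psi^*\cO(-\Theta)\longrightarrow\cG\qquad\text{on }Y^\circ.
\]
By Theorem \ref{thcg}, $s$ has no zero on $Y^\circ_K$. Its divisor is
therefore empty or supported on all of $Y^\circ_k$. In the latter case
$\partial_v\theta$ would vanish on $\Theta_k$ for every $v$ in the image
of the transpose of $\phi_k$, contrary to Section \ref{subsecab}. So $s$
is an isomorphism.

It follows that $\Theta_k$ is smooth away from the origin. It also
follows that the image of $\phi_k$ contains the equation of every
hyperplane spanned by two skew lines of $Z$. Every smooth hyperplane
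section contains two skew lines, so these equations span $V_k^*$. Thus
$\phi$ is an isomorphism.

By flatness, an equation of $\Theta$ vanishes to order three along the
zero section. Its cubic term corresponds under $\phi$ to $cf$, for some
$c\in R$. Suppose that $c$ is not a unit. Then $\Theta_k$ has
multiplicity at least four at the origin. The sections $\partial_v\theta$
have no other common zero on $\Theta_k$, so four general ones cut out a
finite scheme, of length $\Theta_k^5=120$. But its length at the origin
is at least $4\cdot3^4=324$. Hence $c$ is a unit.
\end{proof}

\section{Characterization of the image}\label{secimage}

We first prove that $\cN$ is smooth over $\Z$. This allows us to lift its
points to characteristic zero, where Theorem \ref{thcm} applies.

\subsection{Deformations of a triple point}
Let $k=\bar\F_p$ and $W=W(k)$, and fix $(X_0,\Theta_0)\in\cN(k)$. Let $X$
be the universal deformation of the principally polarized $X_0$, over
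$R=W[[t_1,\dots,t_{15}]]$. Lift $\Theta_0$ to a theta divisor $\Theta$ on
$X$. Let
\[
A=\widehat\cO_{X,0}=R[[x_1,\dots,x_5]],
\]
with maximal ideal $\m$, and let $\theta\in A$ be an equation of
$\Theta$. Write $\theta_0=f(x)+\cdots$ for its image in $k[[x]]$, where
$f$ is a smooth cubic form. All derivatives $\partial_i$ are with respect
to the $x_i$.

The following lemma is a form of the heat equation of \cite{welters}. We
give the proof so as to cover $p=2$.

\begin{lemma}\label{lemheat}
There are linearly independent linear forms $l_1(t),\dots,l_5(t)$ and a
quadratic form $q(t)$ over $k$ such that
\[
\theta\equiv\sum_ix_il_i(t)+q(t)\pmod{(p)+\m^3}.
\]
\end{lemma}

\begin{proof}
Let $\xi$ be a linear form on $\Sym^2(\Lie X_0)^*$, viewed also as a
symmetric bilinear form. Choose an invariant differential operator $D$ on
$X_0$, of order at most two, with symbol $\xi$ and $D1=0$. Then
\[
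D(uw)=D(u)w+uD(w)+\xi(du,dw).
\]
Let $\theta_a=u_{ab}\theta_b$ be local equations of $\Theta_0$. The
vector fields $\eta_{ab}=\xi(d\log u_{ab},\cdot\,)$ form a cocycle, and
so define a deformation $X_\xi$ of $X_0$ over $k[\epsilon]$. The identity
\[
\theta_a+\epsilon D\theta_a=(u_{ab}+\epsilon Du_{ab})\cdot
(1+\epsilon\eta_{ab})(\theta_b+\epsilon D\theta_b)
\]
shows that the functions $\theta_a+\epsilon D\theta_a$ define a divisor
on $X_\xi$. After a choice of origin, $X_\xi$ is thus a principally
polarized abelian scheme. Its Kodaira--Spencer class is the contraction
of $\xi$ with the isomorphism \eqref{eqc1}. So $\xi\mapsto X_\xi$ is an
injective linear map to the tangent space of $R/pR$. Both spaces have
dimension $15$, so it is bijective.

The divisor just constructed differs from the pullback of $\Theta$ to
$X_\xi$ by an infinitesimal translation. Such a translation, like an
infinitesimal change of coordinates or of unit, alters the equation by
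$\epsilon$ times an element of $(\theta_0,\partial_i\theta_0)\subset(x)^2$.
Hence the derivative of $\theta$ in the direction $X_\xi$ is congruent
modulo $(x)^2$ to $D\theta_0$. Since $D$ commutes with invariant vector
fields,
\[
D\theta_0\equiv\sum_ix_i\,\xi(\partial_if)\pmod{(x)^2}.
\]
The linear forms $l_i:\xi\mapsto\xi(\partial_if)$ are independent, because
the $\partial_if$ are.
\end{proof}

\begin{lemma}\label{lemgeneric}
At the geometric generic point of $\cA_{5,\F_2}$, no symmetric theta
divisor is singular at the origin.
\end{lemma}

\begin{proof}
The condition is open and $\cA_{5,\F_2}$ is irreducible
\cite[IV.5.10]{fc}, so one example suffices. On the blowup of $\PP^2$ at
a point, with line class $H$ and exceptional curve $E$, take a general
$C\in|5H-2E|$. By Bertini's theorem it is a smooth curve of genus five
which meets $E$ in two distinct points $a,b$. It is not hyperelliptic,
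since $K_C=(2H-E)|_C$ is very ample. The class $G=(H-E)|_C$ is a base
point free pencil of degree three, and $K_C=2G+a+b$.

A symmetric theta divisor on $\Pic^0(C)$ which is singular at the origin
corresponds to a theta characteristic $\eta$ with $h^0(\eta)\ge2$. The
base point free pencil trick and Riemann--Roch give
\[
4\le h^0(\eta-G)+h^0(\eta+G)=2h^0(\eta-G)+3.
\]
So $\eta=G+c$ for a point $c$, and $2c\sim a+b$. This is impossible on a
nonhyperelliptic curve.
\end{proof}

\begin{proposition}\label{propsmooth}
The stack $\cN$ is smooth over $\Z$ of relative dimension $10$, and
$\cN\to\cA_5$ is unramified.
\end{proposition}

\begin{proof}
It suffices to work at the closed point $(X_0,\Theta_0)$. There is a
section $c\in X(R)$, reducing to $0$, such that the involution
$\sigma(a)=c-a$ preserves $\Theta$. It acts on $A$. Write
\[
\sigma^*x_i=x_i+y_i,\qquad\sigma^*\theta=v\theta,
\]
with $y_i\in\m$ and $v$ a unit. The ideal $(y)$ defines the fixed scheme
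of $\sigma$, which is finite over $R$. At a fixed point the differential
of $\sigma$ is $-1$, so
\begin{equation}\label{eqminustwo}
(\partial_jy_i)\equiv-2\cdot{\rm Id}\pmod{(y)}.
\end{equation}

Every theta divisor is a translate $\Theta-a$, and this is symmetric if
and only if $\sigma(a)=a$. So the complete local ring of $\cN$ is
$A/(\mathfrak a+(y))$, where $\mathfrak a$ is generated by the divided
derivatives $\partial^{(\nu)}\theta$ with $|\nu|\le2$.

These derivatives lie in $\m$. Expanding $\theta(x+y)$ therefore gives
\begin{equation}\label{eqtaylor}
(v-1)\theta=\sum_iy_ig_i,\qquad
g_i\equiv\partial_i\theta\pmod{(y)\m}.
\end{equation}
By Lemma \ref{lemheat}, $g_i\equiv l_i(t)$ modulo $(p)+\m^2$. Thus
$p,g_1,\dots,g_5$ is part of a regular system of parameters of $A$. In
particular $(g)$ is prime, and contains $v-1$ or $\theta$. Moreover, any
vector $w\in A^5$ with $w\cdot g=0$ has the form $Mg$, with $M$ an
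alternating $5\times5$ matrix. Every such matrix has determinant zero.

\emph{We claim that $v-1\notin(g)$.} Suppose that $v-1=b\cdot g$. Then
\eqref{eqtaylor} gives $y=\theta b+Mg$ with $M$ alternating. So the ideal
$(\theta,g)$ contains the $y_i$, and hence the $\partial_i\theta$.
Differentiating and using \eqref{eqminustwo}, we find
\[
-2\cdot{\rm Id}\equiv M\cdot(\partial_jg_i)\pmod{(\theta,g)}.
\]
Taking determinants shows that $32\in(\theta,g)$. Thus $p=2$. In the
factorial ring $A/(g)$ the element $2$ is prime, and $\theta$ is a
nonunit dividing $32$. So $\theta$ lies in the prime ideal
$\mathfrak p=(2,g)$, and the $y_i$ and $\partial_i\theta$ do too. The
ring $A/\mathfrak p$ has dimension $15$ and is finite over $R/2R$. Hence
$\mathfrak p$ lies over the generic point of $\cA_{5,\F_2}$, and there it
gives a symmetric theta divisor singular at the origin. This contradicts
Lemma \ref{lemgeneric}, and proves the claim.

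We may therefore write $\theta=\sum z_ig_i$. Comparison with Lemma
\ref{lemheat} shows that $z_i\in\m$, and that modulo $(p)+\m^2$ each
$z_i$ is $x_i$ plus a linear form in $t$. Put $I=(z,g)$. Then $A/I$ is a
power series ring over $W$ in ten variables, and $R\to A/I$ is
surjective. It remains to show that $I=\mathfrak a+(y)$.

By \eqref{eqtaylor}, $y=(v-1)z+M'g$ with $M'$ alternating. In particular
$(y)\subset I$. If $v-1$ were in $I$, then differentiating and taking
determinants as before would give $32\in I$, which is false. So $v\ne1$
at the generic point of $\Spec A/I$. This point has characteristic zero
and is fixed by $\sigma$. Since $\theta\in I^2$, the theta divisor has
there a multiplicity $d\ge2$, and the action of $\sigma$ on the leading
form shows that $v=(-1)^d$. Hence $d$ is odd, so $d\ge3$. As $I$ is
prime, $\mathfrak a\subset I$.

For the reverse inclusion, work modulo $(p)+\m^2$. The ideal
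$\mathfrak a$ contains $\partial_i\theta\equiv l_i(t)$. For $|\nu|=2$ it
contains $\partial^{(\nu)}\theta$, which is $\partial^{(\nu)}f(x)$ plus a
linear form in $t$. The values of the linear forms $\partial^{(\nu)}f$ at
a vector $w$ are the coefficients of $\partial_wf$, so they have no
common zero $w\ne0$. Thus $\mathfrak a$ contains ten elements which are
independent modulo $(p)+\m^2$. Since $I$ has ten generators, Nakayama's
lemma gives $\mathfrak a=I$.
\end{proof}

\subsection{The immersion}

\begin{lemma}\label{lemsurjective}
Let $k$ be algebraically closed, let $(X,\Theta)\in\cN(k)$, and put
$Z=\kappa(X,\Theta)$. Then $X\cong P(Z)$ as principally polarized abelian
varieties, and $\Theta$ is smooth away from the origin.
\end{lemma}

\begin{proof}
Suppose first that $k=\C$. If $X$ were decomposable, the tangent cone of
$\Theta$ would be defined by a product of forms in two disjoint proper
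sets of variables, and $Z$ would be singular. If $X$ were a hyperelliptic
Jacobian, the singular locus of $\Theta$ would be an irreducible surface,
whereas an ordinary triple point is isolated. So the lemma follows from
Theorems \ref{thcm} and \ref{thcg}. This settles characteristic zero.

In characteristic $p$, Proposition \ref{propsmooth} lets us lift
$(X,\Theta)$ to a point $(\widetilde X,\widetilde\Theta)$ of $\cN$ over
$W(k)$. Let $\widetilde Z$ be its tangent cone. The principally polarized
abelian schemes $\widetilde X$ and $P(\widetilde Z)$ become isomorphic
over a finite extension of $W(k)[1/p]$, hence over its ring of integers.
So $X\cong P(Z)$. By Proposition \ref{proptheta}, $\Theta$ has only one
singular point.
\end{proof}

\begin{theorem}\label{thimmersion}
\begin{enumerate}
\item[(a)] The forgetful map $\cN\to\cA_5$ is a locally closed immersion.
\item[(b)] The morphism $\varpi:\cT\to\cA_5$ factors through $\cN$, and
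$\kappa\circ\varpi\cong{\rm id}$.
\item[(c)] Twisting $P(Z)$ by $\{\pm1\}$-torsors gives an isomorphism
$\cT\times B\{\pm1\}\to\cN$ of stacks over $\Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\pi:\cN'\to\cA_5$ be the finite forgetful map. Any two theta
divisors on an abelian variety are translates. So by Lemma
\ref{lemsurjective}, a geometric fiber of $\pi$ which meets $\cN$ has
only one point. Thus $\cN$ is the full preimage of the open substack
$\cA^\circ=\cA_5\smallsetminus\pi(\cN'\smallsetminus\cN)$. The map
$\cN\to\cA^\circ$ is finite, unramified and injective on geometric
fibers. It is therefore a closed immersion, which proves (a).

By Proposition \ref{proptheta}, $\varpi$ sends every point into $\cN$.
Since $\cT$ is reduced, $\varpi$ factors through $\cN$. The stack
$\Isom(\kappa\circ\varpi,{\rm id})$ is finite and unramified over $\cT$,
because $\cT$ is separated and Deligne--Mumford. Its geometric generic
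fiber is nonempty by Proposition \ref{proptheta}. It is a single point,
as the generic cubic threefold has no nontrivial automorphism \cite{mm}.
Since $\cT$ is normal, the closure of this point is a section. This
proves (b).

For (c), regard $\varpi$ as a section of $\kappa$. It is then a base
change of the diagonal of $\kappa$, and so is finite and unramified. Both
$\cT$ and $\cN$ are smooth over $\Z$ of relative dimension $10$, so
$\varpi$ is finite \'etale. It is surjective by Lemma
\ref{lemsurjective}, and thus $\cN$ is connected.

The degree of $\varpi$ is the number of automorphisms of the polarized
variety $P(Z)$ which act trivially on $Z$, that is, which act on
$\Lie P(Z)$ by scalars. We compute it for a very general complex $Z$. If
a scalar other than $\pm1$ occurs, then $P(Z)$ is isogenous to a power of
an elliptic curve with complex multiplication, and there are only
countably many such polarized varieties. So the degree is two.

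Finally, $\varpi$ is the composition of the \'etale double cover
$\cT\to\cT\times B\{\pm1\}$ with the map in (c). That map is
representable: by (b), and because $-1$ is a nontrivial automorphism
acting trivially on the tangent cone, it is injective on automorphism
groups. It is therefore finite \'etale of degree one.
\end{proof}

\begin{corollary}\label{corschottky}
For a principally polarized abelian fivefold $X$ over an algebraically
closed field, the following are equivalent:
\begin{enumerate}
\item[(a)] $X\cong P(Z)$ for a smooth cubic threefold $Z$;
\item[(b)] a theta divisor on $X$ has exactly one singular point, and
this is an ordinary triple point;
\item[(c)] some symmetric theta divisor on $X$ has an ordinary triple
point at the origin.
\end{enumerate}
\end{corollary}

\begin{proof}
Proposition \ref{proptheta} shows that (a) implies (b), and Lemma
\ref{lemsurjective} that (c) implies (a). Assume (b), and translate
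$\Theta$ so that it is singular at the origin. Then $-\Theta$ is a
translate of $\Theta$ with the same singular point, so $-\Theta=\Theta$.
\end{proof}

This completes the proof of Theorem \ref{tha}. In particular, for smooth
cubic threefolds $Z$ and $Z'$ over an arbitrary scheme, the polarized
isomorphisms of their intermediate Jacobians are given by
\[
\Isom(P(Z),P(Z'))=\Isom(Z,Z')\times\{\pm1\}.
\]

\section{Cubic surfaces}\label{secsurfaces}

We finish by explaining how Theorem \ref{tha} contains
\cite[Thm.~A]{achter}. We work over $\Z[\zeta_3,1/3]$. Let $\cM$ be the
stack of principally polarized abelian fivefolds with an action of
$\Z[\zeta_3]$ of signature $(4,1)$. It is smooth of relative dimension
four \cite[Sec.~2]{kr2}. Let $\cS$ be the stack of smooth cubic surfaces,
and $\cS'$ the stack of smooth cubic forms on vector bundles of rank
four, a $\mu_3$-gerbe over $\cS$. Every object of $\cM$ has the scalar
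automorphisms $\mu_6$. As noted in \cite[Sec.~5]{kr}, these must be
removed in order to compare $\cM$ with $\cS$. Write $\cM^{\rm rig}$ for
the rigidification of $\cM$ along $\mu_6$.

\begin{corollary}\label{corsurfaces}
The construction $f\mapsto P(\{x_4^3=f\})$ gives open immersions
$\cS'\times B\{\pm1\}\to\cM$ and $\cS\to\cM^{\rm rig}$.
\end{corollary}

\begin{proof}
By Theorem \ref{thimmersion}, $\cM\times_{\cA_5}\cN$ is a locally closed
substack of $\cM$, of the form $\cS''\times B\{\pm1\}$. Here $\cS''$
classifies cubic threefolds $Z$ with an automorphism $\gamma$ of order
three which acts on $\Lie P(Z)$ with eigenvalues $\zeta_3$ and
$\bar\zeta_3$, of multiplicities four and one.

The cubic $Z$ lies in $\PP(\Lie P(Z))$, and its equation is an
eigenvector for $\gamma$. In local coordinates adapted to the
eigenspaces, the equation therefore has one of the forms
\[
cx_4^3-f(x_0,\dots,x_3),\qquad x_4\,q(x_0,\dots,x_3),\qquad
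x_4^2\,l(x_0,\dots,x_3).
\]
Only the first can be smooth, and then $c$ is a unit and $f$ is smooth.
Conversely, for such a triple cover, one generator of the covering group
acts with the required eigenvalues. This holds over $\C$ by
\cite[Lem.~2.6]{act}, and the signature is locally constant. Hence
$\cS''\cong\cS'$.

An immersion between smooth stacks of the same relative dimension is
open. This gives the first map, and rigidifying along
$\mu_6=\mu_3\times\{\pm1\}$ gives the second.
\end{proof}

\end{document}
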